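# Ground states of the quantum Heisenberg ferromagnet: completeness in two dimensions and hedgehogs in three

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the infinite-volume ground states of the isotropic quantum Heisenberg ferromagnet, for every spin $S\ge\frac12$. On $\mathbb Z^2$ we find all of them: they are the mixtures of fully polarized states. On $\mathbb Z^3$ this list is incomplete, because there is a pure ground state whose magnetization points asymptotically along $x/|x|$. In every dimension $d\ge3$, all scaling limits of ground states are mixtures of energy-minimizing harmonic maps.

## 1. Introduction

Put a spin $S\in\{\frac12,1,\frac32,\dots\}$ at each site of $\mathbb Z^d$, and let $s_x=\mathbf S_x/S$ be the normalized vector of spin matrices. Set
$$h_{xy}=1-s_x\cdot s_y\ge0\quad(x\ne y),\qquad h_{xx}=0,\qquad H=\sum_b h_b ,$$
where $b$ runs over nearest-neighbour bonds. A state $\omega$ of the quasi-local algebra is a *ground state* if $\omega(B^*[H,B])\ge0$ for all local $B$. This includes every thermodynamic limit of finite-volume ground states, whatever the boundary conditions. The obvious examples are the product states $\omega_n$, fully polarized along $n\in\mathbb S^2$.

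**Previous results.** This model is the point $\Delta=1$ of the XXZ ferromagnets $\Delta\ge1$. In one dimension, Gottstein and Werner [GW] found their zero-energy states. Matsui [M] proved that there are no other ground states for $S=\frac12$ and $\Delta>1$. Koma and Nachtergaele [KN] proved this for all $S$ and $\Delta\ge1$; in particular, every ground state of the isotropic chain is a mixture of the $\omega_n$. Koma, Nachtergaele and Starr [KNS] then wrote: "Finding the complete set of ground states in dimensions two and higher is an important open problem."

For $d\ge2$, interface ground states are known when $\Delta>1$ [ASW, BCF]. A complete list in two dimensions is known for Kitaev's abelian models [CNN], which are gapped and have commuting interactions. The recent proof of spontaneous magnetization [O] concerns translation-invariant equilibrium states. A regularity theory for *classical* lattice spins is developed in [GM], and quantum hedgehogs (Bloch points) have been studied numerically in small systems [K]. To my knowledge, it was not known for any $d\ge2$ whether the isotropic model has ground states other than mixtures of the $\omega_n$.

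**New results.** All three theorems hold for every $S$.

**Theorem 1.** *On $\mathbb Z^2$, the ground states are exactly the states $\int\omega_n\,d\mu(n)$ with $\mu$ a probability measure on $\mathbb S^2$.*

**Theorem 2.** *On $\mathbb Z^3$ there is a pure ground state $\omega$ with*
$$\omega(s_x)-\frac{x}{|x|}\longrightarrow0\qquad(|x|\to\infty).$$
*It is invariant under no nonzero translation. Its energy in the ball of radius $R$ is $4\pi R+O(\sqrt R)$.*

Let $\Lambda_R=\{|x|_\infty\le R\}$ and $E(R)=\sum_{b\subset\Lambda_R}\omega(h_b)$. For $f\in C_c(\mathbb R^d;\mathbb R^3)$ put $s_R(f)=R^{-d}\sum_xf(x/R)\cdot s_x$. A map in $H^1_{\rm loc}(\mathbb R^d;\mathbb S^2)$ is *minimizing* if no compactly supported change lowers its Dirichlet energy.

**Theorem 3.** *Let $d\ge3$ and let $\omega$ be any ground state.*

*(a) $E(R)\le CR^{d-2}$, where $C$ depends only on $S$ and $d$.*

*(b) Every sequence $R\to\infty$ has a subsequence along which*
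$$\omega\big(s_R(f_1)\cdots s_R(f_j)\big)\to\mathbb E\prod_{i=1}^j\int f_i\cdot m^\infty$$
*for all $j$ and $f_1,\dots,f_j$, where $m^\infty$ is a random minimizing map.*

We use one deep classical result, due to Almgren and Lieb [AL, §2] and based on [BCL].

> **(AL)** A minimizing map $\mathbb R^3\to\mathbb S^2$ is constant or equals $O(x-X)/|x-X|$ with $O\in O(3)$ and $X\in\mathbb R^3$.

So on $\mathbb Z^3$ only constants and single hedgehogs can appear at large scales, and by Theorem 2 both do. I do not classify the three-dimensional ground states microscopically, construct defects for $d\ge4$, or treat $\Delta>1$.

**Method.** The difficulty in Theorem 2 is quantum delocalization. Hedgehog boundary conditions force a singular core, but if the core spread out like a quantum particle, the limit state would be a mixture of the $\omega_n$. We show that the position of the core can be read from the spins at any distance $r$, and that the readings at consecutive scales nearly agree. Since total spin is conserved, a reading costs only $O(r^{-3/2})$ in energy. A delocalized core could therefore be located from far away and translated back almost for free. Hence a pinning field localizes it uniformly as the field tends to zero. The sharp energy bounds we need come from positivity of the XXZ kink interaction used in [KNS].

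**Notation.** A bond $b=(x,y)$ is oriented in a positive coordinate direction, and $\nabla_bf=f_y-f_x$. For a state $\rho$ write
$$m_x=\rho(s_x),\qquad \mathrm{Cov}_{xy}=\rho(s_x\otimes s_y)-m_x\otimes m_y,\qquad \|Y\|_\rho=\rho(Y^*Y)^{1/2}.$$
Constants $C$ depend only on $S$ and $d$.

## 2. Tools

### Local channels

A local channel is a map $\Phi(B)=\sum K_i^*BK_i$, with $\sum K_i^*K_i=1$ and all $K_i$ supported in one finite set. It changes the energy of $\omega$ by
$$\sum_b\omega(\Phi(h_b)-h_b)=\sum_i\omega(K_i^*[H,K_i]).$$
*A state is a ground state if and only if no local channel lowers its energy* (compare [BKR]). One direction is clear. For the other, unitary channels near the identity give $\omega([H,B])=0$ for all local $B$. The semigroup generated by $Y\mapsto B^*YB-\frac12\{B^*B,Y\}$ then gives $\omega(B^*[H,B])\ge0$.

### Two operator inequalities

Realize spin $S$ on the symmetric subspace of $2S$ qubits, so that $s_x$ is the average of their Pauli vectors. An inequality that is affine in each $s_x$ separately then follows from the case $S=\frac12$ by averaging.

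For $S=\frac12$ we have $h_{xy}=(1-T_{xy})^2$, where $T_{xy}$ is the swap. For distinct $x_0,\dots,x_j$, the swap $T_{x_0x_j}$ is a product of the $T_{x_{i-1}x_i}$, each used at most twice. This gives the path inequality (compare [CGS])
$$h_{x_0x_j}\le4j\sum_{i=1}^jh_{x_{i-1}x_i}.\tag{2.1}$$

Next let $0\le g\le1$ and $\gamma=\sqrt{1-g^2}$. The kink interaction
$$\gamma h_b+(1-\gamma)(1-s^3_xs^3_y)-g\nabla_bs^3$$
is nonnegative. Indeed, for $S=\frac12$ its only nonzero block is $2\begin{pmatrix}1+g&-\gamma\\-\gamma&1-g\end{pmatrix}$. Using $1-\gamma\le(g^2+g^4)/2$ and rotating, we obtain for every $G\in\mathbb R^3$
$$h_b\ge G\cdot\nabla_bs-\tfrac12|G|^2+\tfrac12(G\cdot s_x)(G\cdot s_y)-2|G|^4 .$$
(For $|G|>1$ this is trivial.) Taking expectations,
$$\rho(h_b)\ge G\cdot\nabla_bm-\tfrac12|G|^2-|G|^2\big(|\mathrm{Cov}_b|+|\nabla_bm|^2+2|G|^2\big).\tag{2.2}$$

### A Cauchy–Schwarz bound

Let $K$ act on one or two sites and be unitarily equivalent there to $1-n\cdot s_x$ or to $h_{xy}$. If $P$ projects onto its kernel, then $1-P\le CK$. Let $B$ act on the same sites, with $PBP=0$, and let $Y=Y^*$ act elsewhere. From $B=(1-P)B+PB(1-P)$ we get
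$$|\rho(BY)|\le C\|B\|\,\rho(K)^{1/2}\|Y\|_\rho.\tag{2.3}$$
The kernel of $h_{xy}$ consists of symmetric vectors, so (2.3) applies to every $B$ that is odd under the swap. It also applies to $s_x-n$, with $K=1-n\cdot s_x$. Hence, for $x\ne y$,
$$|m_x-m_y|^2+|\rho(s_x\times s_y)|^2\le C\rho(h_{xy}),\qquad|\mathrm{Cov}_{xy}|^2\le C(1-|m_x|).\tag{2.4}$$

### Soft measurements

Let $d\ge3$. Call $B=\text{const}+\sum f_x\cdot s_x$ an *average at scale $r$* if $f$ is real, is supported on at most $C'r^d$ sites, and satisfies $|f|\le C'r^{-d}$ and $\sum_b|\nabla_bf|\le C'/r$. We measure it with the Kraus operators
$$(2\pi\sigma^2)^{-1/4}e^{-(B-\hat B)^2/4\sigma^2},\qquad\sigma=r^{-5/4},$$
where $\hat B\in\mathbb R$ is the outcome.

**Lemma 4.** *Measure at most $C'$ averages $B_i$ at scale $r$ in succession. Let $\rho$ be the state conditioned on the outcomes, and let $\Phi$ be the channel obtained by forgetting them. Then, with a larger $C'$,*
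$$\sum_b\|\Phi(h_b)-h_b\|\le C'r^{-3/2},\qquad\mathbb E\,\rho\big((B_i-\hat B_i)^2\big)\le C'r^{-5/2}.$$
*Moreover $\|\Phi(Y)-Y\|\le C'r^{-7/2}\|Y\|$ if $Y$ acts on at most two sites.*

*Proof.* For one measurement, $\Phi(Y)=\mathbb E\,e^{i\tau B}Ye^{-i\tau B}$, where $\tau$ is a centred Gaussian of variance $1/4\sigma^2$. So $\|\Phi(Y)-Y\|\le\sigma^{-2}\|[B,[B,Y]]\|$, which gives the last claim. Since $h_b$ commutes with $s_x+s_y$, we have $\|[B,[B,h_b]]\|\le C\|f\|_\infty|\nabla_bf|$, which gives the first. These bounds add under composition.

Just after $B_i$ is measured, the mean of $(B_i-\hat B_i)^2$ is $\sigma^2$. On average, the later measurements conjugate by an independent random unitary $U$. Since $\|[B_i,B_j]\|\le C'r^{-d}$, we have $\mathbb E\|U^*B_iU-B_i\|^2\le C'\sigma^{-2}r^{-2d}\le C'\sigma^2$. ∎

## 3. Refilling a box: Theorems 1 and 3(a)

We measure all spins in a box and replace them by a product state that matches the outside. The one-dimensional proof in [KN] also inserts a state chosen according to the boundary spins.

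Let $d\ge2$ and let $\rho$ be any state. Fix integers $1\le t\le R$, $1\le p\le R/10$ and $r\in[3R,4R]$. Put
$$L=\{r-t\le|x|_\infty\le r\},\qquad\mathcal A=\{2R\le|x|_\infty\le4R+1\},$$
$$\delta_x=p^{-d}\Big(1+\sum_{|z-x|_\infty\le3p}\rho(h_{xz})\Big).$$
Let $F=E(6R)-E(R)$, computed in $\rho$. Applying (2.1) along coordinate paths gives
$$\sum_{x\in\mathcal A}\delta_x\le C(p^2F+R^dp^{-d}).\tag{3.1}$$

At each $z\in\Lambda_r$, measure the component of $s_z$ along a uniformly random coordinate vector. Let $\hat s_z$ be that vector times three times the result. Then $|\hat s_z|\le3$, and $\mathbb E\,\hat s_z\cdot\hat s_{z'}=1-\rho(h_{zz'})$ for $z\ne z'$. So for real coefficients $a_z$,
$$\mathbb E\Big|\sum a_z\hat s_z\Big|^2\le\Big(\sum a_z\Big)^2-\sum_{z,z'}a_za_{z'}\rho(h_{zz'})+9\sum a_z^2 .$$
For $x\in\Lambda_r$, let $\bar x$ be the nearest point of $\Lambda_{r-p}$, and set
$$u_x=\sum_zc(z-\bar x)\hat s_z,\qquad c(z)=\prod_{i=1}^d\frac{(p-|z_i|)_+}{p^2}.$$
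We have $\sum c=1$, $0\le c\le p^{-d}$ and $|\nabla c|\le p^{-d-1}$. Also $h_{zz'}\le8(h_{xz}+h_{xz'})$. Therefore, for $b=(x,y)\subset\Lambda_r$,
$$\mathbb E|u_x|^2\le1+9p^{-d},\qquad\mathbb E|\nabla_bu|^2\le Cp^{-2}\delta_x.\tag{3.2}$$

**Lemma 5.** *Let $q:\Lambda_r\to\mathbb R^3$ be either constant or $\mathbb S^2$-valued. It may be random and may depend on the outcomes. There is a channel on $\Lambda_r$ after which the bonds meeting $\Lambda_r$ have total energy at most*
$$\mathbb E\Big[\frac12\sum_{b\subset\Lambda_r}|\nabla_bq|^2+C\sum_{b\subset L}|\nabla_bq|^2+\frac C{t^2}\sum_{x\in L}|u_x-q_x|^2\Big]+\frac C{p^2}\sum_{x\in L}\delta_x+C\sum_{|y|_\infty=r+1}\delta_y .$$
*The average over $r\in[3R,4R]$ of the last two terms is at most*
$$C(t+p^2)\big(F/R+R^{d-1}p^{-d-2}\big).\tag{3.3}$$

*Proof.* We use the random projection of [HKL]. Choose $a$ uniformly in the ball $\{|a|\le\frac12\}$. Let $\pi_a(U)$ be the point where the ray from $a$ through $U$ meets $\mathbb S^2$. Then $\pi_a$ fixes $\mathbb S^2$, and $|\pi_a(U)-\pi_a(U')|\le C|U-U'|/|U-a|$. Since $|a|^{-2}$ is locally integrable in $\mathbb R^3$,
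$$\mathbb E_a|\pi_a(U)-\pi_a(U')|^2\le C|U-U'|^2.\tag{3.4}$$
Put $\zeta_x=(1-(r-|x|_\infty)/t)_+$ and $U_x=q_x+\zeta_x(u_x-q_x)$. After the measurement, prepare each spin $x\in\Lambda_r$ fully polarized along $\pi_a(U_x)$.

A bond inside $\Lambda_r$ now has energy $\frac12|\nabla_b\pi_a(U)|^2$. In $\Lambda_{r-t}$ this equals $\frac12|\nabla_bq|^2$. In $L$, (3.4) and (3.2) bound it as stated.

Now let $y\notin\Lambda_r$ be adjacent to $x\in\Lambda_r$, and let $\mu_y$ be the expectation of $s_y$ given the outcomes. Then
$$\mathbb E(1-u_x\cdot\mu_y)=\sum_zc(z-\bar x)\rho(h_{zy})\le\delta_y .$$
With (3.2) this gives $\mathbb E(|u_x-\mu_y|^2+1-|\mu_y|^2)\le11\delta_y$. The new energy of this bond is $\frac12\mathbb E(|\pi_a(u_x)-\mu_y|^2+1-|\mu_y|^2)$. It is at most $C\delta_y$, by (3.4) with $U'$ a unit vector nearest to $\mu_y$.

Finally, (3.3) follows from (3.1). ∎

**Proof of Theorem 3(a), for all $d\ge2$.** In a ground state, $E(R)$ is at most the bound of Lemma 5, for every $r$. Take $q=0$, $t=\lceil\theta R\rceil$ and $p=\lceil\sqrt t\,\rceil$. Since $t^{-d/2}\le t^{-1}$, for $R\ge R_0(\theta)$ we get
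$$E(R)\le C_1\theta E(6R)+C_1\theta^{-1}R^{d-2}.$$
Choose $\theta$ with $C_1\theta\le6^{-d-1}$ and iterate, using the trivial bound $E(R)\le CR^d$. This gives $E(R)\le CR^{d-2}$. ∎

**Proof of Theorem 1.** For $d=2$ we now know that the total energy is finite, so $F\to0$ as $R\to\infty$. Apply Lemma 5 with $t=R$, $p=\lceil K\sqrt R\,\rceil$ for a fixed $K\ge1$, and $q$ the mean of $u$ over $L$. The Poincaré inequality on this annulus and (3.2) give
$$t^{-2}\,\mathbb E\sum_L|u_x-q|^2\le Cp^{-2}\sum_L\delta_x .$$
Hence $E(R)\le CK^2F+CK^{-2}$ by (3.3). Let $R\to\infty$ and then $K\to\infty$. We obtain $\omega(h_b)=0$ for every bond.

In the qubit realization, every swap of two qubits on adjacent sites therefore has expectation $1$. These swaps generate all finite permutations. By the bosonic de Finetti theorem [HM], a state supported on the symmetric subspace of every finite set of qubits is a mixture of infinite powers of pure states. These are the $\omega_n$. Conversely, a state of zero energy is a ground state. ∎

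## 4. Scaling limits: Theorem 3(b)

**Conditioning.** Cover $\Lambda_{JR}$ by disjoint cubes $Q$ of side $\lfloor R/J\rfloor$. Softly measure the three components of the mean spin $\bar s_Q$ of each cube. Let $J\to\infty$ so slowly with $R$ that the constants in Lemma 4 are $R^{o(1)}$. Let $\rho_R$ be the conditioned state, and put $m^R(x)=\rho_R(s_{\lfloor Rx\rfloor})$.

Let $g_R\ge0$ be the largest amount by which a channel on $\Lambda_{JR}$ can lower the energy of $\rho_R$. A measurement followed by an outcome-dependent channel is itself a local channel. So $\mathbb Eg_R\to0$ by Lemma 4.

By part (a) and Lemma 4, the expected energy of $\rho_R$ in $\Lambda_{TR}$ is $O(R^{d-2})$ for each $T$. By (2.4) and the Kolmogorov–Riesz criterion, the laws of $m^R$ are tight in $L^2_{\rm loc}$. Also, by (2.1),
$$1-|\rho_R(\bar s_Q)|^2\le C(R/J)^{2-d}\sum_{b\subset Q}\rho_R(h_b)+\sum_{i}\mathrm{Var}_{\rho_R}(\bar s^{\,i}_Q).$$
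Averaging over cubes shows that $\mathbb E(1-|m^R|^2)\to0$ in $L^1_{\rm loc}$.

Pass to a subsequence and use a Skorokhod coupling. Then, almost surely:

- $g_R\to0$;
- the energy of $\rho_R$ in each $\Lambda_{TR}$ is $O(R^{d-2})$;
- $m^R\to m^\infty$ in $L^2_{\rm loc}$, with $|m^\infty|=1$.

By (2.4), the variance of $s_R(f)$ in $\rho_R$ tends to zero. The measurement channel is a mixture of spin rotations through angles that are $o(1)$ in mean. These two facts give the convergence of moments in (b). It remains to show that $m^\infty$ is minimizing.

**Lower bound.** Fix a sample, and let $\nu$ be a vague limit point of $R^{2-d}\sum_{b=(x,y)}\rho_R(h_b)\delta_{x/R}$. On bonds of direction $i$, apply (2.2) with $G=R^{-1}f_i(x/R)$, where $f_i\in C_c^\infty$. By (2.4) the error terms sum to $o(R^{d-2})$. Thus
$$\nu\Big(\bigcup_i\operatorname{supp}f_i\Big)\ge\sum_i\int\big(-\partial_if_i\cdot m^\infty-\tfrac12|f_i|^2\big).$$
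Hence $m^\infty\in H^1_{\rm loc}$ and $\nu\ge\frac12|\nabla m^\infty|^2dx$.

**Upper bound.** Let $m'\in H^1_{\rm loc}(\mathbb R^d;\mathbb S^2)$ equal $m^\infty$ outside $[-T,T]^d$, where $T\in\mathbb N$. Apply Lemma 5 to $\rho_R$, with $TR$ in place of $R$ and
$$t=\lceil\theta R\rceil,\qquad p=\lceil R^{2/5}\rceil,\qquad q_x=m'\big((x+\tau)/R\big),$$
where $\tau$ is uniform in $[0,1)^d$. By (2.4) and (3.2),
$$\mathbb E|u_x-m_x|^2\le1-|m_x|^2+C\delta_x^{1/2}.$$
With (3.1) and the convergence of $m^R$, this gives $\mathbb E\sum_L|u_x-q_x|^2=o(R^d)$.

Average over $r$. The bound (3.3) and the term $\sum_{b\subset L}|\nabla_bq|^2$ contribute $O(\theta R^{d-2})$. Letting $R\to\infty$ and then $\theta\to0$ yields
$$\int\beta\,d\nu\le\frac12\int\beta|\nabla m'|^2,\qquad\beta(x)=\min\{1,(4-|x|_\infty/T)_+\}.$$
Since $\beta=1$ wherever $m'\ne m^\infty$, the two bounds show that $m^\infty$ is minimizing. ∎

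## 5. Energy relative to the hedgehog

The rest of the paper proves Theorem 2. Shift the lattice to $\mathbb Z^3+(\frac12,\frac12,\frac12)$, and put
$$n_x=\frac x{|x|},\qquad w_x=s_x-n_x,\qquad N_x=1-n_x\cdot s_x,\qquad v_x=\rho(w_x).$$
For $b=(x,y)$, let $r_b=|y|$ and let $O_b$ be the smallest rotation taking $n_y$ to $n_x$. Its angle is $O(1/r_b)$. Define
$$\tilde h_b=1-s_x\cdot O_bs_y=N_x+N_y-w_x\cdot O_bw_y,\qquad e_b=\tilde h_b+\frac{N_x+N_y}{r_b^2},$$
$$D(\rho)=\sum_b\rho(e_b),\qquad\ell(\rho)=\sum_x\frac{\rho(N_x)}{|x|^2},\qquad V(\rho)=\sum_b\frac{|\mathrm{Cov}_b|}{r_b^2}.$$
Call $\rho$ *admissible* if $D(\rho)<\infty$. For a classical hedgehog centred at $X$, the quantity $\ell$ is comparable to $|X|$. We will construct an admissible ground state.

For $k\ge-1$, let $\Sigma_k=\{2^k\le|x|_\infty<2^{k+1}\}$. A bond $(x,y)$ is assigned to the shell containing $y$. Let $D_k,\ell_k,V_k$ be the contributions of $\Sigma_k$. Note that $\ell_k\le D_k$ and $\ell_k\le C2^k$. For any such sequence write
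$$F_k^+=F_{k-1}+F_k+F_{k+1},\qquad F_k^{++}=F_k^++F_{k+1}^+ .$$

### Local estimates

If $K\ge0$ and $U$ is unitary, then $U^*KU\le2K+2\|K\|\|U-1\|^2$. This gives the second of the relations
$$2\rho(N_x)=|v_x|^2+1-|m_x|^2,\qquad h_b\le2\tilde h_b+Cr_b^{-2}.\tag{5.1}$$
For $Y=Y^*$ supported away from $b$, and for real $f$, we also have
$$|\rho(Y\nabla_bw)|\le C\rho(e_b)^{1/2}\|Y\|_\rho,\tag{5.2}$$
$$|\rho(w_x\times O_bw_y)|\le C\rho(\tilde h_b)^{1/2}\rho(N_x+N_y)^{1/2},\tag{5.3}$$
$$\Big\|\sum f_xw_x^i\Big\|_\rho\le C\|f\|_2+C\sum|f_x|\rho(N_x)^{1/2}.\tag{5.4}$$

For (5.2), apply (2.3) to both terms of $\nabla_bw=(O_bs_y-s_x)-(O_b-1)w_y$. In particular $|\nabla_bv|^2\le C\rho(e_b)$.

For (5.3), rotate the spin at $y$. The operator becomes $B=(s_x-n_x)\times(s_y-n_x)$, whose components are Hermitian and odd under the swap. It annihilates the vector polarized along $n_x$ at both sites, because the cross product of a complex vector with itself vanishes. Let $P_0$ project onto that vector and $P$ onto $\ker h_b$. Then
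$$B=(1-P)B(1-P_0)+(1-P_0)PB(1-P),$$
and Cauchy–Schwarz applies.

For (5.4), write $w^i_x=c_x+c_x^*$, where $c_x$ annihilates $\ker N_x$. Then $c=\sum f_xc_x$ satisfies $\|c\|_\rho\le C\sum|f_x|\rho(N_x)^{1/2}$ and $\|[c,c^*]\|\le C\|f\|_2^2$.

The next lemma is a replacement estimate in the spirit of [GPV]. Its additive errors are summable over scales. Let $\alpha\le1$ be a power of $2$, and partition $\Sigma_k$ into dyadic cubes of side $\alpha2^k$. Let $\sigma_k$ be the largest standard deviation, in $\rho$, of a component of the mean spin of one of these cubes. If $\alpha2^k<1$, use no cubes and put $\sigma_k=0$.

**Lemma 6.** *With $r=2^k$,*
$$V_k\le C\alpha D_k^++C\min(\ell_k^+,r\sigma_k)+C_\alpha/r .$$

*Proof.* We may assume that $r$ is large. Fix a cube $Q$ and a bond $b=(x,y)$ with $y\in Q$.

Consider the nested dyadic cubes from $\{y\}$ up to $Q$. The uniform measure on the cube of side $2^j$ can be transported along coordinate paths to the uniform measure on the next cube, with flow $O(4^{-j})$ per bond. Adding these flows gives a unit flow from $y$ to the uniform measure on $Q$. If $x\in Q$, send the mass $1/|Q|$ ending at $x$ to $y$ instead, and divert the flow through $x$ along paths of bounded length around $x$. We obtain
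$$w_y=\bar w_Q+\sum_{b'}\theta^b_{b'}\nabla_{b'}w+O(|Q|^{-1}),\qquad|\theta^b_{b'}|\le\frac C{(1+\operatorname{dist}(b',y))^2}.$$
Here the bonds $b'$ avoid $x$ and lie within distance $2$ of $Q$.

Let $D_Q$ and $N_Q$ be the sums of $\rho(e_{b'})$ and $\rho(N_z)$ over this neighbourhood of $Q$. Fix components $i,j$, and let $\epsilon_b$ be the sign of $\mathrm{Cov}^{ij}_b$. Summing over the bonds $b$ with $y\in Q$,
$$\sum_b|\mathrm{Cov}^{ij}_b|=\rho(Y\bar w^j_Q)+\sum_{b'}\rho(Y_{b'}\nabla_{b'}w^j)+O(1),$$
where
$$Y=\sum_b\epsilon_b(w^i_x-v^i_x),\qquad Y_{b'}=\sum_b\epsilon_b\theta^b_{b'}(w^i_x-v^i_x).$$
Since $\rho(Y)=0$, the first term is at most $C|Q|\sigma_k$ in modulus. By (5.4) it is also at most $C(1+N_Q)$.

Each $Y_{b'}$ is supported away from $b'$. On a box of side $C\alpha r$, the kernel $(1+|z|)^{-2}$ has bounded $\ell^2$ norm, and its $\ell^1$ norm is $O(\alpha r)$. So (5.4) and Young's inequality give
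$$\sum_{b'}\|Y_{b'}\|_\rho^2\le C\big(|Q|+(\alpha r)^2N_Q\big).$$
Now use (5.2), sum over $Q$ and divide by $r^2$. Since $\sum_QN_Q\le Cr^2\ell_k^+\le Cr^2D_k^+$, the second term contributes at most
$$C(D_k^+/r)^{1/2}+C\alpha D_k^+\le C\alpha D_k^++C/(\alpha r).\qquad∎$$

Put
$$\Gamma_b=r_b^{-1}|\rho(w_x\times w_y)|+r_b^{-2}|\rho(w_x\otimes w_y)|.$$
Lemma 6, (5.1) and (5.3) imply that for every $\eta>0$,
$$\sum_{b\in\Sigma_k}\Gamma_b\le\eta D_k^++C_\eta(\ell_k^++2^{-k}).\tag{5.5}$$

### The renormalized energy

Let $h^0_b=\frac12|\nabla_bn|^2$. Direct expansion gives
$$h_b-h_b^0=\nabla_bn\cdot\nabla_bw+t_b,\qquad t_b=\tilde h_b+w_x\cdot(O_b-1)w_y.\tag{5.6}$$
The matrix $O_b-1$ is antisymmetric up to $O(r_b^{-2})$. Hence $|\rho(t_b-\tilde h_b)|\le C\Gamma_b$.

Let $\Delta_1$ be the lattice Laplacian. For admissible $\rho$ define
$$\mathcal E(\rho)=\sum_b\rho(t_b)-\sum_x\Delta_1n_x\cdot v_x .$$
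We have $-\Delta_1n=2n/|x|^2+O(|x|^{-4})$ and $n_x\cdot v_x=-\rho(N_x)$. So by (5.5) the absolute values of the terms sum to at most $C(D+1)$, and
$$\mathcal E=\sum_b\rho(t_b)-2\ell+O(1),\qquad D\le2\mathcal E+C(\ell+1).\tag{5.7}$$

Fix a smooth radial function $\chi$ with $0\le\chi\le1$, equal to $1$ for $|x|\le1.8$ and to $0$ for $|x|\ge1.9$. Let $c_b$ be the midpoint of $b$. For $a\in\mathbb Z^3$, let $\rho^a$ be the translate of $\rho$ with $\rho^a(s_x)=\rho(s_{x+a})$.

**Lemma 7.** *If $\rho$ is admissible, then*
$$\mathcal E(\rho)=\lim_{T\to\infty}\sum_b\chi(c_b/T)\,\rho(h_b-h^0_b).\tag{5.8}$$
*Moreover $\rho^a$ is admissible, and*
$$\mathcal E(\rho^a)=\mathcal E(\rho),\qquad\ell(\rho^a)\le C(\ell(\rho)+|a|).\tag{5.9}$$

*Proof.* Insert (5.6) in (5.8) and sum by parts. Since $\chi$ is radial and $\partial_rn=0$, the extra coefficient of $v_x$ produced by the cutoff is $O(T^{-4})$. It is supported on $O(T^3)$ sites. This proves (5.8).

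Let $n^a_x=n_{x-a}$, so that $|n^a_x-n_x|\le2|a|/|x-a|$. By (5.1),
$$1-n^a_x\cdot m_x\le2\rho(N_x)+|n_x^a-n_x|^2 .$$
Use this for $|x-a|>|a|$, where $|x|\le2|x-a|$, and use the trivial bound elsewhere. This gives the estimate for $\ell(\rho^a)$. The rotations $O_b$ built from $n^a$ and from $n$ differ by $O_a(r_b^{-2})$. So the inequality preceding (5.1) shows that $\rho^a$ is admissible.

By (5.8), $\mathcal E(\rho^a)-\mathcal E(\rho)$ is the limit of
$$\sum_b\big[\chi((c_b-a)/T)-\chi(c_b/T)\big]\rho(h_b).$$
Insert (5.6). For the part $h_b^0$, the first-order Taylor term cancels under $x\mapsto-x$, and the remainder is $O(1/T)$. The other parts are $O\big(T^{-1}(\sqrt{TD}+D+1)\big)$. So the limit is zero. ∎

By (5.8), a local channel changes $\mathcal E$ by exactly the amount by which it changes the energy.

## 6. Rigidity

For functions on $\mathbb R^3$ put $\|u\|_*^2=\int|u|^2|x|^{-2}dx$, and let $n^X(x)=n(x-X)$. By scaling, $\|n^X-n\|_*^2=c_1|X|$ for an absolute constant $c_1>0$.

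**Proposition 8.** *Let $\rho_j$ be admissible states, and put $L_j=\ell(\rho_j)$. Suppose that*
$$L_j\to\infty,\qquad V(\rho_j)=o(L_j),\qquad\limsup\mathcal E(\rho_j)/L_j\le0 .$$
*Let $v_j$ be the multilinear interpolation of $x\mapsto\rho_j(w_x)$. Then $\mathcal E(\rho_j)/L_j\to0$. Along a subsequence, $v_j(L_j\,\cdot)\to n^X-n$ in $\|\cdot\|_*$, where $|X|=2/c_1$.*

*Proof.* **Step 1: passing to classical fields.** By (5.7), $D(\rho_j)\le CL_j$. For any state, $\sum_br_b^{-2}\rho(e_b)\le C\sqrt D$ by Cauchy–Schwarz, since $e_b$ is bounded. Also
$$\tfrac12(1-|m_y|^2)\le1-m_x\cdot m_y=\rho(h_b)+\operatorname{tr}\mathrm{Cov}_b .$$
With (5.1) this gives
$$\sum_x\frac{1-|m_x|^2}{|x|^2}\le C(V+\sqrt D+1).\tag{6.1}$$

Let $\Psi_c(\xi)=\sup_{|g|\le c}(g\cdot\xi-\frac12|g|^2)$. This function is convex in $\xi$, increases with $c$, and equals $\frac12|\xi|^2$ when $|\xi|\le c$. Apply (2.2) with $G=\nabla_bn+g$ and $|g|\le K/r_b$, and use (5.6). For each $K$ we get
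$$\sum_b\Psi_{K/r_b}(\nabla_bv)\le\sum_b\rho(t_b)+C_K(V+\sqrt D+1).\tag{6.2}$$

Put $f_j=v_j(L_j\,\cdot)$. Then $|f_j|\le2$ and $\|\nabla f_j\|_2\le C$. For a Lipschitz function of $(n,v)$, interpolation changes the lattice norm with weight $|x|^{-2}$ by $O(D^{1/4}+1)=o(\sqrt{L_j})$. So (5.1) and (6.1) give
$$\|f_j\|_*^2\to2,\qquad\big\|2n\cdot f_j+|f_j|^2\big\|_*\to0.\tag{6.3}$$
A partial derivative of the interpolation is a convex combination of bond gradients. So (6.2) and (5.7) give, for every $K$,
$$\sum_i\int\Psi_{K/|x|}(\partial_if_j)\le2+\mathcal E(\rho_j)/L_j+o(1).\tag{6.4}$$

To remove the truncation, let $\varrho$ be a smooth probability density supported in the unit ball, and put
$$P_\eta f(x)=\int f(x+\eta|x|z)\varrho(z)\,dz .$$
The maps $x\mapsto x+\eta|x|z$ have derivative within $\eta$ of the identity. Hence
$$\|P_\eta f_j-f_j\|_*+\|\nabla P_\eta f_j-P_\eta\nabla f_j\|_2\le C\eta .$$
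Integration by parts gives $|P_\eta\partial_if_j|\le C/(\eta|x|)$. So for $K$ a large multiple of $1/\eta$, Jensen's inequality bounds $\frac12\|P_\eta\nabla f_j\|_2^2$ by $1+C\eta$ times the left side of (6.4).

Let $\eta_j\to0$ slowly and put $u_j=P_{\eta_j}f_j$. Then (6.3) holds for $u_j$, and
$$\mathcal I(u_j)\le2\mathcal E(\rho_j)/L_j+o(1),\qquad\text{where }\ \mathcal I(u)=\|\nabla u\|_2^2-2\|u\|_*^2.\tag{6.5}$$

**Step 2: two classical inequalities.** First, if $u\in\dot H^1(\mathbb R^3)$ and $|n+u|=1$, then
$$\mathcal I(u)\ge0.\tag{6.6}$$
This is Lin's argument [L]. For a $3\times3$ matrix $F$ let
$$q(F)=|F|^2+\operatorname{tr}F^2-(\operatorname{tr}F)^2=2|F_{\rm sym}|^2-(\operatorname{tr}F)^2 .$$
Take $F=\nabla(n+u)$. In an orthonormal basis containing $n+u$, one diagonal entry of $F$ vanishes, so $q(F)\ge0$. Using $\nabla n=(1-n\otimes n)/|x|$ and $2n\cdot u=-|u|^2$, we find
$$q(\nabla n+\nabla u)=q(\nabla u)+\frac2{|x|}\partial_r|u|^2 .$$
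Integration by parts shows that the integral of the right side is $\mathcal I(u)$.

Second, every $z\in\dot H^1(\mathbb R^3)$ satisfies
$$\mathcal I(z)\ge\tfrac14\|z\|_*^2-12\|z\|_*\|n\cdot z\|_*.\tag{6.7}$$
The radial derivative supplies $\frac14\|z\|_*^2$ by Hardy's inequality. On each sphere, with normalized measure, let $z_0$ be the mean of $z$ and let $z'$ be its part of spherical degree at least $2$. Then
$$\|\nabla_{\mathbb S^2}z\|^2-2\|z\|^2\ge4\|z'\|^2-2|z_0|^2 .$$
The field $Y=(z_0\cdot n)n-z_0/3$ has degree $2$, and $\|Y\|^2=\frac29|z_0|^2$. Expanding $\|z'+\frac32Y\|^2\ge0$ gives
$$4\|z'\|^2-2|z_0|^2\ge-12\langle n\cdot z,n\cdot z_0\rangle .$$
Integrating in the radius proves (6.7).

**Step 3: compactness.** Along a subsequence, $u_j\to u$ weakly in $\dot H^1$ and almost everywhere, and $|n+u|=1$. Put $z_j=u_j-u$. By the Hölder and Sobolev inequalities,
$$\int_{|x|>T}|u_j|^4|x|^{-2}\le C/T .$$
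Together with bounded convergence on balls, this gives $\big\||u_j|^2-|u|^2\big\|_*\to0$. Then (6.3) gives $\|n\cdot z_j\|_*\to0$. By weak convergence and (6.7),
$$\mathcal I(u_j)=\mathcal I(u)+\mathcal I(z_j)+o(1)\ge\mathcal I(u)+\tfrac14\|z_j\|_*^2+o(1).$$
Now (6.5) and (6.6) force $\mathcal I(u)=0$, $\|z_j\|_*\to0$ and $\mathcal E(\rho_j)/L_j\to0$. The last limit holds along the full sequence, since the argument applies to every subsequence.

Because $-\Delta n=2n/|x|^2$, a compactly supported change of the $\mathbb S^2$-valued map $n+u$ changes its Dirichlet integral and $\mathcal I$ by the same amount. So $n+u$ is minimizing, by (6.6). By (AL) and $\|u\|_*^2=2$, it equals $n^X$ with $|X|=2/c_1$. ∎

We now define the position of the core as read in shell $k$. Let $\chi_k(x)=\chi(x/2^k)$ and
$$A_k(\rho)=\frac3{8\pi}\sum_x\Delta\chi_k(x)\,(1-n_x\otimes n_x)\,v_x\in\mathbb R^3 ,$$
where $\Delta$ is the continuum Laplacian. The sum is supported in $\Sigma_k$, because $\sqrt3<1.8$. Clearly $|A_k|\le C2^k$.

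**Corollary 9.** *The following hold for all admissible states.*

*(a) For every $\varepsilon>0$, $\ \mathcal E\ge-\varepsilon\ell-C_\varepsilon(V+1)$.*

*(b) Given $\varepsilon,M>0$, there are $K,\Theta\ge1$ with the following property. If $\ell=\ell(\rho)>\Theta(\mathcal E_++V+1)$, then some $X\in\mathbb Z^3$ satisfies*
$$\ell(\rho^X)\le\varepsilon\ell,\qquad M\sum_{2^k\ge K\ell/4}\ell_k^{++}\le\varepsilon\ell,$$
$$|A_k-X|\le\varepsilon\ell\quad\text{whenever}\quad K\ell/4\le2^k\le4K\ell .$$

*Proof.* (a) Otherwise there are states with $\mathcal E(\rho_j)<-\varepsilon L_j-j(V(\rho_j)+1)$. Since $\mathcal E\ge-C(\ell+1)$, they satisfy the hypotheses of Proposition 8. They violate its conclusion.

(b) Let $|X|=2/c_1$. For large $|x|$,
$$n^X-n=-(1-n\otimes n)X/|x|+O(|x|^{-2}).$$
The spherical mean of $1-n\otimes n$ is $\frac23$, and $\int|x|^{-1}\Delta[\chi(x/T)]=-4\pi$. Therefore
$$\frac3{8\pi}\int\Delta[\chi(x/T)]\,(1-n\otimes n)(n^X-n)=X+O(1/T),$$
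$$\int_{|x|>T}|n^X-n|^2|x|^{-2}=O(1/T).$$
Choose $K$ to be a large multiple of $1+(1+M)/\varepsilon$. If no $\Theta$ worked, there would be counterexamples $\rho_j$ with $\Theta=j$. Proposition 8 applies to them. Pass to its subsequence and let $X_j\in\mathbb Z^3$ be nearest to $L_jX$. By (6.1) and the two displays, the second and third properties hold for large $j$.

For the first property, use (5.1) with $n^{X_j}$ in place of $n$. Sites within $\theta L_j$ of $X_j$ contribute $O(\theta L_j)$ to $\ell(\rho_j^{X_j})$. On the other sites $|x-X_j|^{-2}\le C_\theta|x|^{-2}$, so they contribute $o(L_j)$ by (6.1) and Proposition 8. Thus all three properties hold for large $j$, a contradiction. ∎

## 7. Measuring the shells

Fix $\alpha$. In shell $k$, softly measure the components of the mean spins of the cubes of Lemma 6. Also measure the observables whose expectations are $2^{-k}A_k$ and $2^{-k}\ell_k$. All of these are averages at scale $2^k$. Let $\hat A_k$ and $\hat\ell_k$ be the resulting readings of $A_k$ and $\ell_k$. From now on $C'$ may depend on $\alpha$ and on other fixed parameters, but not on the state or on the scale $R$ introduced below.

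Let $\omega$ be admissible. Measurements in different shells commute. So all the outcomes have a joint law, and its marginal on a set $J$ of shells is the law obtained by measuring only $J$. Let $\omega_J$ be the conditioned state when only the shells in $J$ are measured, regarded as a function of their outcomes. For infinite $J$, define it by martingale convergence on local observables.

Lemma 4 and (5.8) give
$$|\mathbb E\,\mathcal E(\omega_J)-\mathcal E(\omega)|+|\mathbb E\,\ell(\omega_J)-\ell(\omega)|\le C'\sum_{k\in J}2^{-3k/2},\tag{7.1}$$
$$\mathbb ED_k(\omega_J)\le D_k(\omega)+C'2^{-k/2}.\tag{7.2}$$
Here (7.2) shows that $\omega_J$ is almost surely admissible, and it justifies exchanging $\mathbb E$ with the sum defining $\mathcal E$. For $k\in J$, Lemma 4 also gives
$$\mathbb E\Big[|\hat A_k-A_k(\omega_J)|+|\hat\ell_k-\ell_k(\omega_J)|+2^k\sigma_k(\omega_J)\Big]\le C'2^{-k/4}.\tag{7.3}$$

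Let $\omega_{\rm all}$ be the state obtained by measuring every shell. Lemma 6, (7.2) and (7.3) give
$$\mathbb EV(\omega_{\rm all})\le C\alpha D(\omega)+C' .$$
If $\mathcal E(\omega)\le1$, then $D(\omega)\le C(\ell(\omega)+1)$. Corollary 9(a) then bounds the expected negative part of $\mathcal E(\omega_{\rm all})$, and (7.1) in turn bounds the expected positive part. So for every $\varepsilon'>0$ we can choose $\alpha$ such that
$$\mathbb E\big[\,|\mathcal E(\omega_{\rm all})|+V(\omega_{\rm all})\big]\le\varepsilon'\ell(\omega)+C'\qquad\text{whenever }\mathcal E(\omega)\le1.\tag{7.4}$$

For a large power of two $R$, define on admissible states
$$\mathcal F=\mathcal E+\lambda\ell,\qquad\lambda=R^{-3/2}.$$
By (7.1) and (7.4) with $\varepsilon'=\lambda$, we have $\inf\mathcal F>-\infty$ for each $R$. The product state polarized along $n_x$ at every $x$ shows that $\inf\mathcal F\le0$.

The next lemma is an approximate conservation law for the position of the core. Its right side has no term linear in the displacement $v$.

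**Lemma 10.** *For every $\eta>0$ there is an $M$, independent of $R$, such that for every admissible $\rho$ and every $r=2^k\le R$,*
$$|A_{k+1}-A_k|\le\eta D_k^{++}+M\Big(\ell_k^{++}+r^{-1/4}+r^{5/4}\big(\mathcal F(\rho)-\inf\mathcal F\big)\Big).$$

*Proof.* We may assume that $r$ is large. Fix a unit vector $\xi$, and put
$$\psi=\chi_{k+1}-\chi_k,\qquad\varphi=\psi\,n\times\xi .$$
All bonds meeting the support of $\varphi$ lie in $\Sigma_k\cup\Sigma_{k+1}$. Rotate each spin by the rotation vector $\tau\varphi_x$, where $|\tau|\le1$. The relative rotation across $b$ has rotation vector $\tau\nabla_b\varphi+O(\tau^2/r)$. So the energy changes by
$$\tau Z+O(\tau^2)\sum_b\big(r^{-2}+r^{-1}|\rho(s_x\times s_y)|\big),\qquad Z=\sum_b\nabla_b\varphi\cdot\rho(s_x\times s_y),$$
with sums over those two shells. By (2.4) and (5.1), the error is $O(\tau^2)(r+D_k^{++})$. The term $\lambda\ell$ changes by $O(\lambda|\tau|r)$. Taking $\tau=\pm r^{-5/4}$, we conclude that
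$$|Z|\le r^{5/4}(\mathcal F(\rho)-\inf\mathcal F)+Cr^{-1/4}+Cr^{-5/4}D_k^{++}.\tag{7.5}$$

Now expand $Z$ using $s=n+w$. The part independent of $w$ is $-\sum\varphi\cdot(n\times\Delta_1n)=O(1/r)$. The quadratic part is $O(\sum_b\Gamma_b)$. The linear part is
$$-\sum_x\varphi\cdot(n\times\Delta_1v+v\times\Delta_1n)=-\sum_xv\cdot\Big(\Delta+\frac2{|x|^2}\Big)(\varphi\times n)+O(1/r).$$
Here we summed by parts and replaced $\Delta_1$ by $\Delta$, at a cost $O(r^{-4})$ per site.

We have $\varphi\times n=\psi(1-n\otimes n)\xi$. Since $\psi$ is radial and $(\xi\cdot n)n-\xi/3$ has spherical degree $2$,
$$\Big(\Delta+\frac2{|x|^2}\Big)(\varphi\times n)=(\Delta\psi)(1-n\otimes n)\xi+\frac{4\psi\,(\xi\cdot n)}{|x|^2}\,n .$$
Using $n_x\cdot v_x=-\rho(N_x)$, we obtain
$$Z=-\frac{8\pi}3\,\xi\cdot(A_{k+1}-A_k)+O\Big(\ell_k^{++}+\frac1r+\sum_b\Gamma_b\Big).$$
Combine this with (5.5) and (7.5). ∎

## 8. Proof of Theorem 2

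Choose an admissible $\omega=\omega^{(R)}$ with $\mathcal F(\omega)\le\inf\mathcal F+\lambda$, and put $L=\ell(\omega)<\infty$. Then $\mathcal E(\omega)\le1$ and $D(\omega)\le C(L+1)$. We show that $L$ is bounded independently of $R$.

The parameters are chosen in this order.

1. A small $\varepsilon>0$, depending only on $S$.
2. The constant $M$ of Lemma 10 for $\eta=\varepsilon$.
3. The constants $K,\Theta$ of Corollary 9(b) for $(\varepsilon,M)$.
4. The block ratio $\alpha$.

None of them depends on $R$. Write $\rho=\omega_{\rm all}$ and $\ell=\ell(\rho)$.

**Step 1: the readings are consistent.** Define
$$W=\sum_k\big(|\hat A_k-A_k(\rho)|+|\hat\ell_k-\ell_k(\rho)|\big),\qquad T=\sum_{2^k\le R}\big(|\hat A_{k+1}-\hat A_k|-M\hat\ell_k^{++}\big)_+ .$$
By (7.3), $\mathbb EW\le C'$.

The $k$-th term of $T$ depends only on the outcomes in $J=\{k-1,\dots,k+2\}$. We may therefore estimate its mean by measuring only these shells. This matters, because measuring the inner shells would cost too much energy for Lemma 10. By (7.1) and $2^k\le R$,
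$$\mathbb E\,\mathcal F(\omega_J)-\inf\mathcal F\le C'2^{-3k/2}.$$
Apply Lemma 10 to $\omega_J$, and use (7.2) and (7.3). The mean of the $k$-th term is at most $\varepsilon D_k^{++}(\omega)+C'2^{-k/4}$. Hence
$$\mathbb ET\le C\varepsilon L+C'.\tag{8.1}$$

**Step 2: the outer shells locate the core.** Let $J=\{k:2^k\ge cR/K\}$, with $c\le1$ so small that $\sum_{k\notin J}\ell_k\le R/K$ in every state. Put $\hat\ell=\sum_{k\in J}\hat\ell_k$. Then
$$\ell-R/K-W\le\hat\ell\le\ell+W.\tag{8.2}$$
Let $k_*$ be the least $k$ with $2^k\ge\max(R,K\hat\ell)$, and let $a\in\mathbb Z^3$ be nearest to $\hat A_{k_*}$. The vector $a$ depends only on the outcomes in $J$. We claim that, almost surely,
$$\ell(\rho^a)\le C(\varepsilon\ell+T)+C_\varepsilon\big(\mathcal E_+(\rho)+V(\rho)+W+1\big),\tag{8.3}$$
where $C_\varepsilon$ does not depend on $\alpha$.

*Case 1: $\ell>\Theta(\mathcal E_+(\rho)+V(\rho)+1)$ and $W\le\ell/2$.* Take $X$ from Corollary 9(b). By (8.2),
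$$2^{k_*}\ge\tfrac12(R+K\hat\ell)\ge K\ell/4 .$$
If $2^{k_*}>R$, then $2^{k_*}<2K\hat\ell\le3K\ell$, so $|\hat A_{k_*}-X|\le\varepsilon\ell+W$. If $2^{k_*}=R$, telescope from the least $k$ with $2^k\ge K\ell/4$ up to $k_*$. This gives
$$|\hat A_{k_*}-X|\le2\varepsilon\ell+T+(6M+1)W .$$
By (5.9), $\ell(\rho^a)\le C(\ell(\rho^X)+|a-X|)$. So (8.3) holds.

*Case 2: otherwise.* Then $\ell\le\Theta(\mathcal E_+(\rho)+V(\rho)+1)+2W$. If $2^{k_*}>R$, use $|A_k|\le C2^k$ and (8.2). If $2^{k_*}=R$, telescope from $k=-1$. Either way,
$$|a|\le T+C_\varepsilon(\ell+W+1).$$
Now (8.3) follows from $\ell(\rho^a)\le C(\ell+|a|)$.

Take expectations in (8.3). By (7.1) and (8.1), the first term has mean at most $C\varepsilon L+C'$. Fix $\varepsilon$ so that $C\varepsilon\le\frac14$. Then choose $\alpha$ by (7.4) so that the second term has mean at most $L/4+C'$. Thus
$$\mathbb E\,\ell(\rho^a)\le L/2+C'.\tag{8.4}$$

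**Step 3: recentring.** Measure only the outer shells $J$ and translate by $a$. This gives the admissible competitor $(\omega_J)^a$. By (5.9) and (7.1),
$$\mathcal E(\omega)+\lambda L-\lambda\le\mathbb E\,\mathcal F\big((\omega_J)^a\big)\le\mathcal E(\omega)+C'R^{-3/2}+\lambda\,\mathbb E\,\ell\big((\omega_J)^a\big).$$
Since $\lambda=R^{-3/2}$,
$$L\le\mathbb E\,\ell\big((\omega_J)^a\big)+C'.\tag{8.5}$$

Given the outcomes in $J$, the mean of $\rho$ is $\omega_J$ composed with the measurement channel of the inner shells. By Lemma 4, that channel changes $s_x$ by at most $C'|x|^{-7/2}$ in norm. Hence
$$\mathbb E\,\ell\big((\omega_J)^a\big)\le\mathbb E\,\ell(\rho^a)+C'\sum_x|x|^{-7/2}.$$
With (8.4) and (8.5), this gives $L\le L/2+C'$. Therefore
$$\sup_RD(\omega^{(R)})<\infty .$$

**Step 4: the limit.** Let $\omega$ be a weak-$*$ limit point of $\omega^{(R)}$ as $R\to\infty$. By Fatou's lemma, $D(\omega)<\infty$. A fixed local channel $\Phi$ lowers the energy of $\omega^{(R)}$ by at most $C_\Phi\lambda$. So it cannot lower the energy of $\omega$, and $\omega$ is a ground state.

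The ground states form a compact face of the state space [BR, §5.3.3]. By Choquet's theorem, $\omega$ is an average of pure ground states. Since $D$ is a sum of expectations of nonnegative operators, almost all of them are admissible. Replace $\omega$ by one of these.

We now have $\sum_b|\nabla_bv|^2<\infty$ and $\sum_x|v_x|^2/|x|^2<\infty$. The Sobolev inequality gives $\sum_x|v_x|^6<\infty$, so $\omega(s_x)-x/|x|\to0$. This excludes invariance under any nonzero translation.

Finally, sum (5.6) over the ball of radius $R$. The terms $h_b^0$ give $4\pi R+O(\log R)$, because $\frac12|\nabla n|^2=|x|^{-2}$. The terms $\nabla_bn\cdot\nabla_bv$ give $O(\sqrt R)$, and the terms $t_b$ give $O(1)$. ∎
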